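\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\lk}{lk}

\title{Profinite rigidity of generic Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in each rank at least three, almost all Coxeter groups are profinitely rigid in the absolute sense. This follows from an explicit criterion, which also applies to the reflection group of every compact hyperbolic Coxeter polygon.
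\end{abstract}

\maketitle

\section{Introduction}

Write $\mathcal F(G)$ for the set of finite quotients of a group $G$, taken up to isomorphism. A finitely generated residually finite group $W$ is \emph{profinitely rigid} if it is isomorphic to every finitely generated residually finite group $G$ with $\mathcal F(G)=\mathcal F(W)$. By \cite{DFPR}, this equality holds precisely when the profinite completions $\wh G$ and $\wh W$ are isomorphic.

\begin{thm}\label{main}
Let $(W,S)$ be a sparse Coxeter system with $2$-connected presentation graph. Then $W$ is profinitely rigid.

More precisely, if $G$ is finitely generated and residually finite, then every isomorphism $\wh G\to\wh W$ carries $G$ onto a conjugate of $W$. Moreover, the natural map $\Out(W)\to\Out(\wh W)$ is an isomorphism.
\end{thm}

Here $S$ is finite, and the \emph{label} $m_{ss'}\in\{2,3,\dots,\infty\}$ is the order of the product of distinct $s,s'\in S$. The \emph{presentation graph} $\Gamma$ has vertex set $S$, and has an edge $e=\{s,s'\}$ with label $m_e=m_{ss'}$ whenever this label is finite. It is \emph{$2$-connected} if it is connected, has at least three vertices and has no cut vertex. For $J\subseteq S$ let $\Gamma_J$ be the induced subgraph, and put
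\[
\kappa(J)=1-\frac{|J|}{2}+\sum_{e\in E(\Gamma_J)}\frac{1}{2m_e}.
\]
We call $(W,S)$ \emph{sparse} if $\kappa(J)<0$ whenever $\Gamma_J$ contains a cycle. This is a strict form of the Euler characteristic condition of Jankiewicz and Wise \cite{JW}.

\begin{cor}\label{examples}
A Coxeter group is profinitely rigid in each of the following cases:
\begin{enumerate}
\item it has rank $n\geq3$, and all its labels are finite and at least $n/2+2$;
\item its presentation graph is $2$-connected and planar, of girth at least $5$;
\item it is the reflection group of a compact Coxeter polygon in $\mathbb H^2$.
\end{enumerate}
In particular, if $n\geq 3$ is fixed and the labels are drawn independently and uniformly from $\{2,\dots,m,\infty\}$, then the probability of obtaining a profinitely rigid group tends to $1$ as $m\to\infty$.
\end{cor}

\begin{proof}
Suppose that $\Gamma_J$ contains a cycle, so that $k=|J|\geq3$. In case (1) we have $2\kappa(J)\leq 2-k+k(k-1)/(k+4)=(8-3k)/(k+4)<0$. In case (2), $\Gamma_J$ has at most $\frac53(k-2)$ edges, so $\kappa(J)\leq-(k-2)/12$. In case (3), $\Gamma$ is a cycle, $J=S$, and $-2\pi\kappa(S)$ is the area of the polygon.
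\end{proof}

Corson, Hughes, M\"oller and Varghese \cite{CHMV24} proved that affine Coxeter groups are profinitely rigid; see also \cite{PS}. Beyond the virtually abelian case, the only profinitely rigid Coxeter groups that we know of in the literature are finitely many arithmetic ones, notably the fourteen triangle groups of Bridson, McReynolds, Reid and Spitler \cite{BMRS21}. Hughes, M\"oller and Varghese \cite{HMV} prove rigidity of several families \emph{among Coxeter groups}. They ask whether this relative rigidity holds for virtual surface groups, and in particular for hyperbolic polygon groups. Corollary~\ref{examples}(3) settles the polygon case in the absolute sense.

The arithmetic examples depend on having few representations in $\mathrm{PSL}_2(\mathbb C)$. As in \cite{BMRS20,BMRS21}, we shall map the unknown group $G$ onto $W$, but we use no arithmetic. Instead we construct a quotient of $G$ with good geometry. Let $\cQ$ be the class of hyperbolic, virtually compact special groups in which every finitely generated subgroup is quasiconvex. The \emph{sign character} $W\to\{\pm1\}$ sends $S$ to $-1$. In any group on which it induces a character, we speak of \emph{even} and \emph{odd} elements.

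\begin{prop}\label{quotient}
Let $W$ be as in Theorem~\ref{main}, and let $G$ be a finitely generated residually finite group with an identification $\wh G=\wh W$. Then $G$ has a quotient $H$, with induced map $\theta\colon\wh W\to\wh H$, such that
\begin{enumerate}
\item $\theta$ is injective on $W$, and the sign character factors through $\theta$;
\item non-trivial even elements of finite order in $H$ have finite centralisers;
\item $H\in\cQ$.
\end{enumerate}
\end{prop}

\begin{proof}
In Section~\ref{sec:completion} we construct a continuous quotient $\ol W$ of $\wh W$ in which $W$ embeds and on which the sign character is defined. Let $H$ be the image of $G$ in $\ol W$. The projection $\wh W\to\ol W$ factors through $\theta$, which gives (1). Part (2) follows from Lemma~\ref{centraliser}, and (3) is Proposition~\ref{HinQ}.
\end{proof}

To deduce Theorem~\ref{main}, we regard each cycle of $\Gamma$ as a polygon of involutions in $\wh H$. The geometry of $H$ forces every such polygon into a single conjugate of $H$.

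\begin{remark}
Some hypothesis is needed in Theorem~\ref{main}, since there are right-angled Coxeter groups which are not profinitely rigid \cite{CHMV23}. We do not claim that sparseness is necessary. The $2$-connectedness of $\Gamma$ is used in the last step, and our argument does not decide the rigidity of virtually free groups.
\end{remark}

\section{Ingredients for Proposition~\ref{quotient}}

\subsection{A criterion for membership of $\cQ$}

The class $\cQ$ is closed under passing to subgroups and overgroups of finite index. We use the following known properties.

\begin{thm}\label{known}
Let $H\in\cQ$.
\begin{enumerate}
\item Every product of finitely many cosets of finitely generated subgroups is closed in the profinite topology of $H$ \cite{HW08}, \cite[Theorem 1.1]{Min}.
\item If $C\leq H$ is finitely generated, then there are only finitely many double cosets $CgC$ with $C\cap gCg^{-1}$ infinite \cite{GMRS}.
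\item The inclusion $H\to\wh H$ induces a bijection on conjugacy classes of subgroups of prime order. The normaliser in $\wh H$ of such a subgroup of $H$ is the closure of its normaliser in $H$.
\end{enumerate}
\end{thm}

Part (3) is due to Boggi and Zalesskii \cite{BZ}. Their theorem applies because $H$ is residually finite, good, and of finite virtual cohomological dimension; see \cite{MZ}.

An \emph{RFRS chain} in a group $G$ is a sequence $G=G_0\geq G_1\geq\cdots$ of normal subgroups of finite index, with trivial intersection, such that each map $G_i\to G_i/G_{i+1}$ factors through a torsion-free abelian group \cite{Agol}. A group with such a chain is called \emph{RFRS}. It is torsion-free, and its subgroups are RFRS.

The rational group ring of an RFRS group $G$ embeds in its Linnell skew field $\cD(G)$, and coset representatives for $G_i$ form a basis of $\cD(G)$ over $\cD(G_i)$. Given an epimorphism $\psi\colon G_i\to\Z$, the two \emph{Novikov rings} $R^{\pm}$ consist of the formal sums $\sum_{g\in G_i}a_gg$, with $a_g\in\Q$, which for each $n$ have finitely many terms with $\pm\psi(g)\leq n$. For either sign, $R^\pm$ and $\cD(G_i)$ embed over $\Q G_i$ in a common skew field of twisted Laurent series. For these facts see \cite[Section 3]{OS}.

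\begin{thm}[Kielak {\cite[Theorems 4.13 and 5.2]{Kie}}]\label{kielak}
Let $G\neq1$ be finitely generated with an RFRS chain $(G_i)$, and let $A$ be a square matrix over $\Q G$ which is invertible over $\cD(G)$. Then there are an index $i$ and an epimorphism $\psi\colon G_i\to\Z$ such that $A$, rewritten over $\Q G_i$ by restriction of scalars, is invertible over both $R^+$ and $R^-$.
\end{thm}

It matters to us that the subgroup belongs to the prescribed chain. The subgroup in \cite[Theorem 5.2]{Kie} is a term of the chain to which \cite[Theorem 4.13]{Kie} is applied, and the latter holds for every chain.

Let $\psi$ be a homomorphism from a group to $\Z$. A \emph{periodic subgroup} for $\psi$ is a non-trivial finitely generated subgroup of $\ker\psi$ which is normalised by an element $\tau$ with $\psi(\tau)\neq0$. The use of Novikov rings to find free kernels is due to Kielak--Linton \cite{KL} and Fisher \cite{Fis}; see also \cite{FLS}. We need a version which assumes nothing about dimension or finite presentability.

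\begin{prop}\label{dichotomy}
Let $G\neq1$ be finitely generated with an RFRS chain $(G_i)$. There are an index $i$ and an epimorphism $\psi\colon G_i\to\Z$ with the following property: if $\psi$ has no periodic subgroup, then $\ker\psi$ is free and $G\in\cQ$.
\end{prop}

\begin{proof}
We use left modules and row vectors. Write the augmentation ideal of $\Q G$ as $I_G=(\Q G)^d/Z$. Choose finitely many elements of $Z$ forming a basis of its $\cD(G)$-span. The matrix with these rows has a maximal square submatrix which is invertible over $\cD(G)$. Apply Theorem~\ref{kielak} to this submatrix to obtain $i$ and $\psi$, and put $R=\Q G_i$ and $K=\ker\psi$.

After restricting scalars and permuting coordinates, we have $I_G=R^l/Z$ and a matrix $\Omega=(A\mid A')$ over $R$ with rows in $Z$. The block $A$ has inverses $A_\pm^{-1}$ over $R^\pm$, and each $z\in Z$ is a $\cD(G_i)$-linear combination of the rows of $\Omega$. For $v\in R^l$, let $v'$ be the part of $v$ in the columns of $A$. Computing in the two skew fields of Laurent series gives
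\begin{equation}\label{eq:two}
z=(z'A_+^{-1})\,\Omega=(z'A_-^{-1})\,\Omega\qquad(z\in Z).
\end{equation}

\emph{Step 1: there are a free $\Q K$-module $F$ and $\Q K$-linear maps $\delta\colon I_K\to F$ and $q\colon F\to I_K$ such that the image of $\mathrm{id}-q\delta$ lies in a finitely generated submodule.}

Grade $R$ and $R^\pm$ by $\psi$, and denote truncations by subscripts. For $v\in R^l$ put
\[
\rho(v)=(v'A_+^{-1})_{<0}+(v'A_-^{-1})_{\geq0},\qquad \pi(v)=v-\rho(v)\Omega .
\]
Both truncations are finite sums. Thus $\pi$ is a $\Q K$-linear endomorphism of $R^l$, and $\pi(v)\equiv v$ modulo $Z$. Suppose that the entries of $\Omega$ are supported in degrees $[-n,n]$. For $z\in Z$, equation \eqref{eq:two} gives
\[
\pi(z)=(z'A_+^{-1}-\rho(z))\,\Omega=(z'A_-^{-1}-\rho(z))\,\Omega .
\]
The first product is supported in degrees at least $-n$, and the second in degrees at most $n$. Write $R^l=F_0\oplus F$, where $F_0$ is the part in degrees $[-n,n]$ and $F$ is the rest. Both are free over $\Q K$, the module $F_0$ has finite rank, and $\pi(Z)\subseteq F_0$.

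The $F$-component of $\pi$ therefore descends to a map $\delta\colon I_G\to F$. If $q\colon F\to I_G$ is the natural map, then $\mathrm{id}-q\delta$ takes values in the image of $F_0$. Finally, restrict $\delta$ to $I_K$ and compose $q$ with a $\Q K$-linear retraction $I_G\to I_K$. Such a retraction is induced by $kg\mapsto k$, where $g$ runs over a transversal for $K$ containing $1$.

\emph{Step 2: $K$ is the free product of a finitely generated group and a free group.}

The map $k\mapsto\delta(k-1)$ is a derivation into a free module. By the Almost Stability Theorem of Dicks and Dunwoody \cite[III.8.5 and IV.2.5]{DD}, $K$ acts on a tree with finite, hence trivial, edge stabilisers so that this derivation is inner on every vertex stabiliser.

By Step 1 there is a finitely generated $C\leq K$ such that $\Q K\cdot I_C$ contains the image of $\mathrm{id}-q\delta$. Let $V$ be a vertex stabiliser. There is $w\in I_K$ with $q\delta(k-1)=(k-1)w$ for all $k\in V$, and so $(k-1)(1-w)\in\Q K\cdot I_C$. The image of $1-w$ in $\Q[K/C]$ is thus fixed by $V$. It is non-zero, as its coefficients sum to $1$. Hence $V$ has a finite orbit in $K/C$, that is, some $V\cap gCg^{-1}$ with $g\in K$ has finite index in $V$.

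Apply Grushko's theorem to the action of $C$ on the tree. Its vertex stabilisers are finitely generated, and they are non-trivial for only finitely many $C$-orbits of vertices. Since $K$ is torsion-free, the same two statements follow for $K$. This proves Step 2.

\emph{Step 3: conclusion.}

By Step 2, $K$ is the free product of a free group and finitely many finitely generated, non-cyclic, freely indecomposable groups. By Kurosh's theorem, $G_i$ permutes the $K$-conjugacy classes of the latter factors, so each of them is periodic.

Suppose that there is no periodic subgroup. Then $K$ is free. If $K=1$, then $G_i\cong\Z$ lies in $\cQ$. Otherwise $K$ has infinite rank. An automorphism of $K$ which maps a finitely generated free factor into itself maps it onto itself. Hence no element of $G_i\setminus K$ conjugates a non-trivial finitely generated free factor of $K$ into itself. By Linton's theorem \cite[Corollary 1.2]{Lin}, these conditions imply that $G_i$ is hyperbolic and that its finitely generated subgroups are quasiconvex.

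In particular $G_i$ is finitely presented. By \cite[Theorem A]{BS}, it is an HNN extension whose base and edge groups are finitely generated subgroups of $K$. These are free and quasiconvex, so $G_i$ is virtually compact special by Wise's quasiconvex hierarchy theorem \cite[Theorem 13.3]{Wis21}.
\end{proof}

\subsection{Cocycles on subgroups of $W$}

From now on $W$ is as in Theorem~\ref{main}. A three-element set $J\subseteq S$ generating a finite group would span a triangle with $\kappa(J)>0$. So there is no such set, $W$ is infinite, and the Davis complex $X$ is a contractible $2$-complex \cite{Dav}. Its vertex set is $W$, and every vertex link is $\Gamma$. An edge $e$ of a link is a corner of a $2m_e$-gon. Points with a non-trivial even element in their stabiliser are centres of $2$-cells.

The next lemma is essentially known; compare \cite{JW,FLS}. The curvature count in its proof is that of Wise \cite{Wis04}.

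\begin{lemma}\label{WinQ}
We have $W\in\cQ$. Moreover, there are an RFRS subgroup $M\leq W$ of finite index and an epimorphism $\varphi\colon M\to\Z$ whose kernel $K$ is free.
\end{lemma}

\begin{proof}
The group $W$ is virtually RFRS by \cite{HW10} and \cite{Agol}. By Proposition~\ref{dichotomy}, it suffices to show that $W$ has no torsion-free subgroup $P=L\rtimes\Z$ with $L\neq1$ finitely generated. For such a subgroup, the Wang sequence gives $b_2(P)\geq b_1(P)-1$.

Take a finite connected subcomplex $Y_0$ of $P\backslash X$ which carries generators of $P$ and $b_1(P)-1$ independent classes in $H_2(P;\Q)$. The kernel of $H_1(Y_0;\Q)\to H_1(P;\Q)$ is spanned by finitely many based loops which are trivial in $P$. Form the wedge of $Y_0$ with van Kampen diagrams for these loops. Fold its $1$-skeleton, and identify $2$-cells which have the same boundary and the same image. We obtain a finite complex $Y$ with a map to $P\backslash X$ which is injective on links. The map $\pi_1Y_0\to\pi_1Y$ is onto and kills the chosen loops. Hence $b_1(Y)=b_1(P)$ and $b_2(Y)\geq b_1(P)-1$, so $\chi(Y)\geq0$.

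Collapse free faces of $Y$ until none remain. The result is neither a point nor a circle, because $\pi_1Y$ maps onto the non-cyclic group $P$. Every link is now a subgraph of $\Gamma$ with at least two vertices and no vertex of degree one. We have
\[
\chi(Y)=\sum_{v\in Y^{(0)}}\Bigl(1-\frac{|V(\lk v)|}{2}+\sum_{e\in E(\lk v)}\frac1{2m_e}\Bigr).
\]
If $\lk v$ has an edge, then it contains a cycle, and the summand is at most $\kappa(V(\lk v))<0$. Otherwise the summand is non-positive, and vanishes only if the link consists of two points. As $Y$ is not a circle, $\chi(Y)<0$. This is a contradiction.
\end{proof}

Fix $M$, $\varphi$ and $K$, and an element $t\in M$ with $\varphi(t)=1$. By \cite[Theorem A]{BS}, $M$ is an HNN extension with stable letter $t$ and finitely generated base $B\leq K$. Let $T$ be its Bass--Serre tree, and give the vertex $gB$ the \emph{height} $\varphi(g)$.

Let $U\leq M$ have finite index. The \emph{vertex groups} of $U$ are its stabilisers of vertices of $T$. They are finitely generated subgroups of $K$ and form finitely many conjugacy classes. The quotient of $U$ by the subgroup they generate is the free group $\pi_1(U\backslash T)$. By a \emph{cocycle} on $U$ we always mean a map
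\[
c\colon U\to\Z[x^{\pm1}]\quad\text{with}\quad c(gh)=c(g)+x^{\varphi(g)}c(h).
\]
Its restriction to $K\cap U$ is a homomorphism.

\begin{lemma}\label{cocycles}
There is a normal subgroup $N$ of finite index in $W$, contained in $M$ and consisting of even elements, with the following property. For every $U\leq N$ of finite index, every vertex group $B'$ of $U$ and every prime $p$, there are cocycles $c_1,\dots,c_k$ on $U$ which together induce an injection
\[
H_1(B';\F_p)\to\F_p[x^{\pm1}]^k .
\]
\end{lemma}

\begin{proof}
Let $C$ be a finitely generated free factor of $K$ containing $B$. By Theorem~\ref{known}(2), there is an integer $n$ such that $C\cap gCg^{-1}=1$ whenever $\varphi(g)=n$. Since $t^nCt^{-n}$ is a free factor of $K$, there is a $K$-tree $T'$ with trivial edge stabilisers whose vertex stabilisers are the $K$-conjugates of $t^nCt^{-n}$. The group $B$ acts freely on $T'$, whereas the stabiliser of any vertex of height $n$ in $T$ fixes a vertex of $T'$.

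Choose a $B$-invariant subtree $T'_B\subseteq T'$ with finite quotient, and representatives for its $B$-orbits of edges. Only finitely many elements of $K$ carry one representative to a different one, and none of them lies in $B$. By Theorem~\ref{known}(1), we can choose $N$, normal of finite index in $W$, even and contained in $M$, so that none of them lies in $BN$. Then an element of $K\cap N$ which carries an edge of $T'_B$ into $T'_B$ belongs to $B$.

Let $U\leq N$ have finite index. After conjugating in $M$ we may assume that $B'=B\cap U$. Put $K'=K\cap U$. The map $B'\backslash T'_B\to K'\backslash T'$ is injective on edges, so the composite
\begin{equation}\label{eq:graph}
H_1(B';\F_p)\to H_1(K';\F_p)\to H_1(K'\backslash T';\F_p)
\end{equation}
is injective.

Write $U=K'\rtimes\langle u\rangle$ with $\varphi(u)=d>0$. Then $\cA=H_1(K';\Z)$ is a finitely generated module over $\Lambda=\Z[x^{\pm d}]$, where $x^d$ acts as conjugation by $u$. We claim that the second map in \eqref{eq:graph} kills the $\Lambda/p$-torsion submodule of $\cA/p=H_1(K';\F_p)$.

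The action on $T$ gives a graph of spaces for $U$. Its infinite cyclic cover has fundamental group $K'$ and a height function, which $x^d$ raises by $d$. Let $\cA_{\leq j}$ and $\cA_{\geq j}$ be the images in $\cA/p$ of the homology of the parts of height at most $j$ and at least $j$. A torsion element $a$ lies in the $\F_p$-span of $x^{-d}a,x^{-2d}a,\dots$. Thus $a\in\cA_{\leq j}$ implies $a\in\cA_{\leq j-d}$, and so $a$ lies in every $\cA_{\leq j}$. Likewise it lies in every $\cA_{\geq j}$. By the Mayer--Vietoris sequence at height $n$, it is a sum of classes from vertex groups of height $n$. These fix vertices of $T'$, which proves the claim.

Consequently $H_1(B';\F_p)$ injects into the quotient of $\cA/p$ by its torsion submodule. As $K'$ is free, multiplication by $p$ is injective on $\cA$. So $\cA$ becomes free after localising at the prime ideal $p\Lambda$, whose local ring is a discrete valuation ring. Take coordinates and clear denominators, which lie outside $p\Lambda$. This gives $\Lambda$-linear maps $f_1,\dots,f_k\colon\cA\to\Lambda$ whose reductions modulo $p$ have the torsion submodule of $\cA/p$ as their common kernel. Define $c_j(gu^m)=f_j(g)$ for $g\in K'$ and $m\in\Z$.
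\end{proof}

\subsection{A completion of $W$}\label{sec:completion}

Put $N_0=N$ and
\[
N_{i+1}=\ker\bigl(N_i\to(H_1(N_i;\Z)/\mathrm{torsion})\otimes\Z/(i+2)!\bigr).
\]
These subgroups are normal of finite index in $W$. Call $U\leq N$ \emph{open} if it contains some $N_i$. By construction,
\begin{equation}\label{eq:open}
f^{-1}(m\Z)\text{ is open whenever $U$ is open, $f\in\mathrm{Hom}(U,\Z)$ and $m\geq1$.}
\end{equation}
By induction, all terms of an RFRS chain of $N$ are open, so $\bigcap N_i=1$. Thus $W$ embeds in
\[
\ol W=\varprojlim W/N_i,
\]
and the sign character extends to $\ol W$. For the rest of this section, a bar over a subgroup denotes its closure in $\ol W$.

The definition uses only integral cohomology classes, which will make the image of $G$ virtually RFRS. The next lemma shows that classes modulo $p$ are controlled as well.

\begin{lemma}\label{acyclic}
Let $U$ be open and let $p$ be a prime.
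\begin{enumerate}
\item Every homomorphism from $U$ to a pro-$p$ group extends continuously to $\ol U$.
\item We have $\varinjlim_iH^j(N_i;\F_p)=0$ for all $j\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By induction on the order of a finite $p$-group, it suffices to show that every homomorphism $\alpha\colon U\to\F_p$ has open kernel. Let $B'$ be a vertex group of $U$, and take $c_1,\dots,c_k$ from Lemma~\ref{cocycles}. For large $m$, the finite group $H_1(B';\F_p)$ still injects after reduction modulo $x^m-1$. On $U\cap\varphi^{-1}(m\Z)$, the reductions of the $c_j$ modulo $x^m-1$ are homomorphisms to $\Z^m$. By \eqref{eq:open}, the subgroup on which they all vanish modulo $p$ is open. Its intersection with $B'$ lies in $\ker\alpha$.

Doing this for each conjugacy class of vertex groups, we find $N_i\leq U$ such that $\alpha$ vanishes on all vertex groups of $N_i$. Then $\alpha|_{N_i}$ factors through the free group $\pi_1(N_i\backslash T)$, so it lifts to $\Z$. Now apply \eqref{eq:open} again.

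(2) The case $j=1$ follows from (1), and the case $j\geq3$ from $\dim X=2$. For $j=2$, write $U=K'\rtimes\langle u\rangle$ as in the proof of Lemma~\ref{cocycles}, and consider the open subgroups $U_m=K'\rtimes\langle u^m\rangle$. Since $K'$ is free, $H_2(U_m;\F_p)$ is the kernel of $x^{dm}-1$ on $\cA/p$. The map to $H_2(U;\F_p)$ is multiplication by $1+x^d+\dots+x^{d(m-1)}$. The torsion submodule of $\cA/p$ is finite. If $m$ is $p$ times the order of $x^d$ on this submodule, then the map is zero, and so is its dual.
\end{proof}

\begin{lemma}\label{centraliser}
Every non-trivial even element of finite order in $\ol W$ has finite centraliser.
\end{lemma}

\begin{proof}
We use Smith theory. It suffices to consider an even element $g$ of prime order $p$. The group $C=\langle g\rangle$ acts compatibly on the finite complexes $X_i=N_i\backslash X$. Let $i$ be so large that $g\notin\ol{N_i}$. Every point of the fixed set $X_i^C$ lifts to a point of $X$ fixed by a non-trivial even element of $W$. So $X_i^C$ is finite.

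As $\dim X_i=2$, restriction in Borel equivariant cohomology is an isomorphism
\[
H^3_C(X_i;\F_p)\cong H^3_C(X_i^C;\F_p)=\mathrm{Map}(X_i^C,\F_p).
\]
By Lemma~\ref{acyclic}(2) and the Serre spectral sequence, the direct limit of the left-hand side is $H^3(C;\F_p)=\F_p$. The direct limit of the right-hand side is the space of continuous $\F_p$-valued functions on $\varprojlim X_i^C$. Hence this profinite set is a single point. The centraliser of $g$ fixes that point, while $\ol N$ acts freely on $\varprojlim X_i$. Thus the centraliser meets the finite index subgroup $\ol N$ trivially.
\end{proof}

Now fix a prime $p$. Let $\Z_p$ be the $p$-adic integers, and extend $\varphi|_N$ continuously to $\varphi\colon\ol N\to\Z_p$. Embed $\F_p[x^{\pm1}]$ in $\cO=\F_p[[y]]$ by $x=1+y$. Let $c$ be a cocycle on an open subgroup $U$. By Lemma~\ref{acyclic}(1), applied to the pro-$p$ group $\cO\rtimes\Z_p$, the reduction of $c$ modulo $p$ extends to a continuous map $\ol c\colon\ol U\to\cO$ satisfying the cocycle identity. In particular,
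\begin{equation}\label{eq:conj}
\ol c(ghg^{-1})=x^{\varphi(g)}\,\ol c(h)\qquad\text{if $g,h\in\ol U$ and $\varphi(h)=0$.}
\end{equation}
A \emph{pro-$p$ element} is one that topologically generates a pro-$p$ group. We write $g_p$ for the pro-$p$ component of $g$ in $\ol{\langle g\rangle}$.

\begin{lemma}\label{detect}
Let $U$ be open, and let $h\in\ol U$ be a non-trivial pro-$p$ element with $\varphi(h)=0$. Then there are an open subgroup $U'\leq U$ with $h\in\ol{U'}$ and a cocycle $c$ on $U'$ with $\ol c(h)\neq0$.
\end{lemma}

\begin{proof}
Consider those $i$ for which $N_i\leq U$ and $h\notin\ol{N_i}$. Let $U_i/N_i$ be the cyclic $p$-group generated by $h$ in $U/N_i$. Let $\alpha_i\colon\ol{U_i}\to\F_p$ be the homomorphism which factors through this group and sends $h$ to $1$.

Suppose first that some $\alpha_i$ vanishes on all vertex groups of $U_i$. On $U_i$, both $\alpha_i$ and $\varphi$ then factor through the free group $\pi_1(U_i\backslash T)$. Prescribing values on a basis, we obtain a cocycle $c$ on $U_i$ which reduces to $\alpha_i$ modulo $(p,x-1)$. Hence $\ol c(h)\neq0$.

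Otherwise, for every $i$ some vertex group of $U_i$ maps onto $U_i/N_i$, so $h$ fixes a vertex of the finite graph $N_i\backslash T$. By compactness, it fixes a vertex of $\varprojlim N_i\backslash T$. Choose one $i$, and put $U'=U_i$ and $\alpha=\alpha_i$. The vertex set of the inverse limit is a finite union of coset spaces $\ol{U'}/\ol{B'}$, with $B'$ a vertex group of $U'$. So some $\ol{U'}$-conjugate $h'$ of $h$ lies in one of the groups $\ol{B'}$.

Take $c_1,\dots,c_k$ from Lemma~\ref{cocycles} for this $B'$. The continuous homomorphism $(\alpha,\ol c_1,\dots,\ol c_k)$ on $\ol{B'}$ maps $B'$ onto a finite group. Hence it takes the same value on $h'$ as on some $b\in B'$. Since $\alpha(b)=1$, the class of $b$ in $H_1(B';\F_p)$ is non-zero. Thus $\ol c_j(h')\neq0$ for some $j$, and $\ol c_j(h)\neq0$ by \eqref{eq:conj}.
\end{proof}

On a periodic subgroup, by contrast, cocycles are forced to vanish.

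\begin{lemma}\label{vanish}
Let $U$ be open and let $\psi\colon\ol U\to\Z_p$ be a continuous homomorphism. Let $L\leq\ker\psi$ be an abstractly finitely generated subgroup, normalised by an element $\tau\in\ol U$ with $\psi(\tau)\neq0$. Then $\ol c$ vanishes on $\ol L\cap\ker\varphi$ for every cocycle $c$ on $U$.
\end{lemma}

\begin{proof}
We deform $c$ in the direction of $\psi$. Let $E$ be the fraction field of $\cO$, on which $g\in\ol U$ acts by $x^{\varphi(g)}$. Let $g$ act on $R=\cO[[z]]$ and on $E[[z]]$ by $x^{\varphi(g)}(1+z)^{\psi(g)}$. The localisation $R_{(z)}$ is a local ring with residue field $E$.

Let $\varphi(U)=d\Z$. Since $K\cap U$ is free, Shapiro's lemma gives $H_2(U;\F_p[x^{\pm d}])=0$. Flat base change and duality give $H^2(U;E)=0$. The coboundary map $C^1\to C^2$ of the finite aspherical $2$-complex $U\backslash X$ is therefore onto with coefficients in $E$. By Nakayama's lemma it is onto, and hence split, with coefficients in $R_{(z)}$. It follows that $H^1(U;R_{(z)})\to H^1(U;E)$ is onto. Principal crossed homomorphisms also lift, so every crossed homomorphism $U\to E$ lifts to $R_{(z)}$.

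Lift the reduction of $c$, and clear denominators on a finite generating set of $U$. By Lemma~\ref{acyclic}(1), applied to $R\rtimes\Z_p^2$, we obtain a continuous crossed homomorphism $\tilde c\colon\ol U\to R$ with
\[
\tilde c\equiv f\,\ol c\pmod z\qquad\text{for some }f\in\cO\setminus\{0\}.
\]

The group $L$ acts on $E[[z]]$ coefficientwise. So $H^1(L;E[[z]])=V[[z]]$, where $V=H^1(L;E)$ has finite dimension over $E$. The element $\tau$ acts on $V[[z]]$ as $(1+z)^{\psi(\tau)}\sigma$ with $\sigma\in\mathrm{GL}(V)$. The series $(1+z)^{\psi(\tau)}$ is non-constant, hence transcendental over $E$. Therefore $\det((1+z)^{\psi(\tau)}\sigma-1)\neq0$, and $\tau$ fixes no non-zero class.

But $\tau$ fixes the class of $\tilde c|_L$, because $\tilde c$ is defined on $\langle L,\tau\rangle$. So this class is zero. Setting $z=0$, we find $b\in E$ with $\ol c(g)=(x^{\varphi(g)}-1)b$ for all $g\in L$. By continuity this formula holds on $\ol L$, and the lemma follows.
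\end{proof}

\subsection{The image of $G$}

For groups with the same finite quotients as a free group, Jaikin-Zapirain \cite{JZ} proved the RFRS property, and Wang \cite{Wan} showed that they contain no mapping tori of non-trivial finitely generated groups. Being virtually RFRS is not a profinite invariant in general \cite{Jan}, so we work with a quotient of $G$ which has this property by construction.

\begin{prop}\label{HinQ}
Let $G$ be finitely generated and residually finite with $\wh G=\wh W$. Then the image $H$ of $G$ in $\ol W$ belongs to $\cQ$.
\end{prop}

\begin{proof}
Put $H_i=H\cap\ol{N_i}$. These are infinite, finitely generated, normal subgroups of finite index in $H$, with trivial intersection. By \eqref{eq:open}, the map $N_i\to H_1(N_i;\Z)/\mathrm{torsion}\cong\Z^b$ extends to a map $\ol{N_i}\to\wh\Z^b$, whose kernel lies in $\ol{N_{i+1}}$. Since $\wh\Z^b$ is torsion-free, $(H_i)$ is an RFRS chain in $H_0$.

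Every homomorphism $H_i\to\Z$ extends to a continuous homomorphism $\ol{N_i}\to\Z_p$. Indeed, the preimage of $H_i$ in $G$ has profinite completion $\wh{N_i}$, because $\wh G=\wh W$. The resulting map $\wh{N_i}\to\Z_p$ factors through $\ol{N_i}$ by Lemma~\ref{acyclic}(1). An element of $H_i\setminus H_{i+1}$ survives under some homomorphism $H_i\to\Z$, so in particular
\begin{equation}\label{eq:ppart}
g_p\neq1\qquad\text{for all }g\in H_0\setminus\{1\}.
\end{equation}

By Proposition~\ref{dichotomy}, it remains to show that no $\psi\colon H_i\to\Z$ has a periodic subgroup. Suppose that $L$ is one, normalised by $\tau\in H_i$ with $\psi(\tau)\neq0$, and extend $\psi$ to $\ol{N_i}$. For each open $U\leq N_i$, the group $L\cap\ol U$ is finitely generated and dense in $\ol L\cap\ol U$. It is normalised by a positive power of $\tau$ lying in $\ol U$. By Lemma~\ref{vanish}, $\ol c$ vanishes on $\ol L\cap\ol U\cap\ker\varphi$ for every cocycle $c$ on $U$. Lemma~\ref{detect} now shows that $\ol L\cap\ker\varphi$ has no non-trivial pro-$p$ element. So $\varphi$ is injective on $L$ by \eqref{eq:ppart}.

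Choose $a\in L\setminus\{1\}$. Then $\varphi(a)\neq0$, and $\tau$ commutes with $a$ because $\varphi(\tau a\tau^{-1})=\varphi(a)$. The pro-$p$ element
\[
h=\tau_p^{\,\varphi(a)}\,a_p^{-\varphi(\tau)}
\]
commutes with $a$ and satisfies $\varphi(h)=0$. It is non-trivial, since $\psi(h)=\varphi(a)\psi(\tau)\neq0$. Let $U'$ and $c$ be given by Lemma~\ref{detect}, and choose $m\geq1$ with $a^m\in\ol{U'}$. By \eqref{eq:conj} we have $(x^{m\varphi(a)}-1)\,\ol c(h)=0$. Both factors are non-zero elements of the domain $\cO$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $G$, $H$ and $\theta$ be as in Proposition~\ref{quotient}. Closures are now taken in $\wh H$. We use standard properties of the hyperbolic group $H$: centralisers of elements are finitely generated, an infinite cyclic subgroup has finite index in its centraliser, and the orders of finite subgroups are bounded by some $\mu$.

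\begin{lemma}\label{two}
The common centraliser in $H$ of two distinct odd involutions $r,r'\in H$ has order at most $\mu$.
\end{lemma}

\begin{proof}
The common centraliser centralises the non-trivial even element $rr'$. If $rr'$ has finite order, then it is finite by Proposition~\ref{quotient}(2). Otherwise $\langle rr'\rangle$ has finite index in the centraliser of $rr'$. Since $r$ inverts $rr'$, the common centraliser meets $\langle rr'\rangle$ trivially, and is again finite.
\end{proof}

\begin{lemma}\label{polygon}
Let $k\geq2$, and read indices modulo $k$. Let $r_1,\dots,r_k\in\wh H$ be pairwise distinct odd involutions, and suppose that $\gamma_1,\dots,\gamma_k\in\wh H$ satisfy
\[
r_j\in\gamma_jH\gamma_j^{-1}\cap\gamma_{j+1}H\gamma_{j+1}^{-1}\qquad\text{for all }j.
\]
Then $\gamma_1H=\dots=\gamma_kH$.
\end{lemma}

\begin{proof}
We approximate the given configuration by polygons in $H$, and then bound their size. We may assume that $\gamma_1=1$. Put
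\[
a_j=\gamma_j^{-1}r_j\gamma_j\in H,\qquad b_j=\gamma_{j+1}^{-1}r_j\gamma_{j+1}\in H,\qquad\xi_j=\gamma_j^{-1}\gamma_{j+1}.
\]
Then $\xi_j^{-1}a_j\xi_j=b_j$ and $\xi_1\cdots\xi_k=1$. By Theorem~\ref{known}(3), the set $E_j=\{g\in H\mid g^{-1}a_jg=b_j\}$ is non-empty and its closure contains $\xi_j$.

Let $\Delta$ be any normal subgroup of finite index in $H$ such that the $r_j$ remain distinct modulo $\ol\Delta$. The set $E_j\cap\xi_j\ol\Delta$ is a coset of the finitely generated group $C_H(a_j)\cap\Delta$, and its closure contains $\xi_j$. The product of these $k$ cosets therefore has $1$ in its closure. By Theorem~\ref{known}(1), it contains $1$. Taking partial products, we find $g_1=1,g_2,\dots,g_k\in H$ with $g_j\equiv\gamma_j$ modulo $\ol\Delta$ and $g_j^{-1}g_{j+1}\in E_j$ for all $j$. The elements
\[
\rho_j=g_ja_jg_j^{-1}=g_{j+1}b_jg_{j+1}^{-1}
\]
are odd involutions in $H$. They are pairwise distinct, because $\rho_j\equiv r_j$ modulo $\ol\Delta$.

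Fix a Cayley graph of $H$ for a finite generating set, and form a geodesic polygon with sides $[g_j,g_{j+1}]$. All bounds below are independent of $\Delta$. The involution $\rho_j$ moves the endpoints of the $j$th side by the distances $|a_j|$ and $|b_j|$. By hyperbolicity, it moves every vertex of that side a bounded distance. Geodesic $k$-gons are uniformly thin, so every vertex $v$ of the $j$th side is also at bounded distance from another side, say the $j'$th. Hence $v^{-1}\rho_jv$ and $v^{-1}\rho_{j'}v$ lie in a finite set $D\subseteq H$ which does not depend on $\Delta$.

If two vertices $v,w$ of the $j$th side give the same $j'$ and the same pair of elements of $D$, then $wv^{-1}$ centralises $\rho_j$ and $\rho_{j'}$. By Lemma~\ref{two}, each side therefore has at most $k|D|^2\mu$ vertices. Thus the $g_j$ lie in a finite subset of $H$ independent of $\Delta$. As $\Delta$ can be taken arbitrarily small, the $\gamma_j$ lie in that finite subset too.
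\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Use the given isomorphism to identify $\wh G$ with $\wh W$, and take $H$ and $\theta$ as above.

Let $e=\{s,s'\}$ be an edge of $\Gamma$. Choose a subgroup $P$ of prime order in $\langle\theta(ss')\rangle$. It consists of even elements and is normalised by $\theta(s)$ and $\theta(s')$. By Theorem~\ref{known}(3), there is $\gamma_e\in\wh H$ with $\gamma_e^{-1}P\gamma_e\leq H$. The normaliser of this subgroup in $H$ is finite by Proposition~\ref{quotient}(2). By Theorem~\ref{known}(3) again, it is the whole normaliser in $\wh H$. Hence
\[
\theta(s),\ \theta(s')\in\gamma_eH\gamma_e^{-1}.
\]

Let $e_1,\dots,e_k$ be the consecutive edges of an embedded cycle in $\Gamma$, and let $s_j$ be the common vertex of $e_j$ and $e_{j+1}$. The $\theta(s_j)$ are pairwise distinct odd involutions, so Lemma~\ref{polygon} gives $\gamma_{e_1}H=\dots=\gamma_{e_k}H$. In a $2$-connected graph, any two edges lie on a common embedded cycle. So all the cosets $\gamma_eH$ are equal to a single coset $\gamma H$, and $\gamma^{-1}\theta(W)\gamma\leq H$. This subgroup is finitely generated, and it is dense in $\wh H$ because $\theta$ is onto. By Theorem~\ref{known}(1), it equals $H$.

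Thus $\theta$ restricts to an isomorphism $W\to\gamma H\gamma^{-1}$. Since $\wh H$ is the profinite completion of $\gamma H\gamma^{-1}$, the map $\theta\colon\wh W\to\wh H$ is itself an isomorphism. It sends $G$ to $H$ and $W$ to $\gamma H\gamma^{-1}$. Hence $G$ and $W$ are conjugate in $\wh W$, and $W$ is profinitely rigid.

Applying this conclusion to automorphisms of $\wh W$ shows that $\Out(W)\to\Out(\wh W)$ is onto. For injectivity it suffices to show that every $\gamma\in\wh W$ normalising $W$ lies in $W$. Take $G=W$ with the standard identification, so that $H=W$. Lemma~\ref{polygon}, with $k=2$, $\gamma_1=1$, $\gamma_2=\gamma$ and two distinct elements $r_1,r_2\in S$, gives $\gamma\in W$.
\end{proof}

\end{document}
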